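\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{note}[equation]{Note}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\LK}{L_{K(1)}}
\newcommand{\ip}{[\tfrac1p]}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\uE}{\underline{E}}
\DeclareMathOperator{\tr}{tr}
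\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator*{\colim}{colim}

\title{$K(1)$-local K-theory and the trace conjecture for group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Farkas on traces of idempotents in group rings: for every group $G$, a prime can divide the denominator of the Kaplansky trace of a finitely generated projective $\bC G$-module only if $G$ has an element of that order.
We deduce this from an extension to arbitrary groups of Frobenius' congruence for characters of finite groups.
The proof compares the $p$-adic regulator on topological cyclic homology with $K(1)$-localization, and it works at every prime, including 2.
We also show that the assembly map from finite subgroups to $K(\bC G)$ is split injective after $K(1)$-localization, for every group $G$.
\end{abstract}

\maketitle

\section{Introduction}

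The cyclotomic trace links the K-theory that governs high dimensional manifolds to arithmetic.
For the sphere spectrum, its fiber is described by the K-theoretic Tate-Poitou duality of Blumberg and Mandell \cite{BM}, which Cho \cite{Cho} extended to the prime 2 and Braunling \cite{Braunling} to higher dimensional schemes.
That description starts from a local fact: after $K(1)$-localization, the topological cyclic homology of a $p$-adic ring of integers is the K-theory of its field of fractions.
For manifolds with fundamental group $G$, one has to replace rings of integers by group rings, and for a general $G$ little is known about their K-theory even in degree zero.
In this paper we apply the same local fact to group rings, and use it to answer a question about $K_0$ for all groups.

Let $G$ be a group, $k$ a field of characteristic zero, and $P$ a finitely generated projective $kG$-module.
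Write $P\cong (kG)^ne$ for an idempotent matrix $e$.
For $g\in G$, let $r_P(g)\in k$ be the sum of the coefficients of the conjugates of $g$ in $\tr e=\sum_i e_{ii}$.
The class function $r_P$ is the \emph{Hattori-Stallings rank} of $P$.
It depends only on $P$, and it is supported on finitely many conjugacy classes.
The number $r_P(1)$ is the \emph{Kaplansky trace}.

\begin{theorem}[\cite{Kaplansky,Zalesskii}]\label{classical}
The Kaplansky trace $r_P(1)$ is a rational number.
If $P=kG\,e$ for an idempotent $e\in kG$ other than $0$ and $1$, then $0<r_P(1)<1$.
\end{theorem}

Farkas \cite{Farkas} conjectured that every prime dividing the denominator of $r_P(1)$ is the order of an element of $G$.
Equivalently, $r_P(1)$ should lie in the ring $\Lambda^G\subset\bQ$ obtained from $\bZ$ by inverting the orders of the finite subgroups.
This is the algebraic form of L\"uck's trace conjecture.
It is known for groups that satisfy the Baum-Connes conjecture \cite{Lueck} or the Farrell-Jones conjecture \cite{BLR}.
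Our purpose is to prove it with no hypothesis on $G$.

Call a subset $\Sigma\subset G$ \emph{$p$-stable} if it is closed under conjugation and
\[ g\in\Sigma\iff g^p\in\Sigma. \]
The elements of $p$-power order form a $p$-stable set, and so do the elements of finite order.
We write $r_P(\Sigma)$ for the sum of $r_P$ over the conjugacy classes contained in $\Sigma$.

\begin{theorem}[Integrality of Hattori-Stallings ranks]\label{mainthm}
Let $G$ be any group, $k$ a field of characteristic zero, and $P$ a finitely generated projective $kG$-module.
Let $p$ be a prime and $\Sigma\subset G$ a $p$-stable subset.
Then $r_P(\Sigma)$ is an algebraic number, and all of its conjugates in $\Qbar_p$ lie in $\bZ_p$.
\end{theorem}

The conjecture of Farkas follows in a stronger form, which locates the $p$-torsion in the support of $r_P$.

\begin{corollary}\label{farkas}
If $p$ divides the denominator of $r_P(1)$, then $r_P(g)\neq0$ for some $g\ne1$ of $p$-power order.
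Hence $r_P(1)\in\Lambda^G$.
If $G$ is torsion-free, then $r_P(1)$ is an integer, and $0$ and $1$ are the only idempotents of $kG$.
\end{corollary}

Theorem~\ref{mainthm} also gives information when $G$ has $p$-torsion.
Let $g$ have finite order prime to $p$.
Its \emph{$p$-section} $S_p(g)$ is the set of elements of finite order whose prime-to-$p$ part is conjugate to $g$.

\begin{corollary}\label{frobenius}
If $g$ has order $m$ prime to $p$, then $r_P(S_p(g))$ is an algebraic number whose conjugates in $\Qbar_p$ lie in $\bZ_p[\mu_m]$.
In particular, $r_P(g)$ is integral at $p$ if the centralizer of $g$ has no element of order $p$.
\end{corollary}

For finite $G$ this is the classical congruence which says that the sum of a character over a $p$-section is divisible by the $p$-part of $|G|$.

Next suppose that $G$ is of type $FP$ over $\bQ$, so that $\bQ$ has a finite resolution by finitely generated projective $\bQ G$-modules $P_i$.
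Its Euler characteristic is $\chi(G)=\sum_i(-1)^ir_{P_i}(1)$; see \cite{Bass}.
Applying Corollary~\ref{farkas} to each $P_i$ gives the following, which Brown \cite{Brown} proved for virtually torsion-free groups of finite homological type.

\begin{corollary}
If $G$ is of type $FP$ over $\bQ$, then every prime dividing the denominator of $\chi(G)$ is the order of an element of $G$.
\end{corollary}

The difficulty in Theorem~\ref{mainthm} lies in the denominators of the matrix $e$.
The method of Zalesskii, Formanek \cite{Formanek} and Bass \cite{Bass} reduces $e$ modulo $p$ and applies the Frobenius.
Berrick and Hesselholt \cite{BH} recast this method in terms of topological Hochschild homology.
It requires $e$ to be integral at $p$, and in that case $r_P(1)$ is integral at $p$ for trivial reasons.

We treat the remaining primes as follows.
Suppose for simplicity that $e\in\bQ_pG$, and choose $N$ with $p^Ne\in\bZ_pG$.
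Then $p^Ne$ defines a ring map from the order $R=\bZ_p[x]/(x^2-p^Nx)$ to $\bZ_pG$.
A $p$-stable set defines a map of cyclotomic spectra $\THH(\bZ_pG)\to\THH(\bZ_p)$, so we obtain a map
\[ \TC(R)\to\TC(\bZ_p). \]
We compute this map in two ways.
Rationally, it is read off from $r_P(\Sigma)$ by means of the $p$-adic regulator.
After $K(1)$-localization, $R$ cannot be distinguished from $\bZ_p\times\bZ_p$, so the idempotent becomes integral and $N$ disappears.
The two computations rest on the Beilinson fiber square of Antieau, Mathew, Morrow and Nikolaus \cite{AMMN} and on a theorem of Bhatt, Clausen and Mathew \cite{BCM}, respectively.
The use of conjugacy classes to split the cyclotomic spectrum of a group ring goes back to B\"okstedt, Hsiang and Madsen \cite{BHM}.

The same ingredients give a Novikov type theorem with finite coefficients.
For a ring $\Lambda$, let
\[ \alpha_\Lambda\colon\colim_{G/H}K(\Lambda H)\to K(\Lambda G) \]
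be the assembly map \cite{DL}, where the colimit runs over the orbits $G/H$ with $H$ finite.

\begin{theorem}\label{assembly}
Let $G$ be any group and $p$ any prime.
Let $k$ be $\bC$, or an algebraic extension of $\bQ_p$ which is a splitting field for the finite subgroups of $G$.
Then $\LK\alpha_k$ has a retraction.
If the classifying space for proper actions $\uE G$ has a model of dimension $d$, then $\alpha_\bC$ is split injective on $\pi_n(-;\bZ/m)$ for all $n\ge d$ and $m\ge2$.
\end{theorem}

For comparison, the rational injectivity theorems of \cite{BHM,LRRV} for integral group rings need finiteness conditions on homology, and \cite{LRRV} also needs a conjecture of Leopoldt-Schneider type.
The splitting of $\THH$ used in our proof is the one from \cite{LRRV}.

We add two remarks on the scope of the results.
First, the torsion-free case of Corollary~\ref{farkas} is also a consequence of the conjecture of Bass that $r_P$ vanishes on elements of infinite order.
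To the best of our recollection, a proof of that conjecture was announced by OpenAI in 2026.
We have not been able to consult that work and do not use it, and in the torsion-free case we claim only a different proof.
Bass' conjecture concerns the support of $r_P$, and does not address denominators when $G$ has torsion.
Second, the Farrell-Jones conjecture predicts that $r_P(1)$ lies in the \emph{subgroup} of $\bQ$ generated by the numbers $1/|H|$ for finite $H\subset G$.
We do not prove this sharper statement, and we prove nothing about group $C^*$-algebras.

In Section~\ref{s1}, we recall the $K(1)$-local K-theory of $p$-adic rings and construct the regulator as a natural transformation of cyclotomic spectra.
In Section~\ref{s2}, we attach a cyclotomic trace to each $p$-stable set and prove Theorem~\ref{assembly}.
In Section~\ref{s3}, we show that cyclotomic traces take integral values on idempotents, and deduce the main theorem and its corollaries.

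\section{Local K-theory and construction of the regulator}\label{s1}

This section prepares the two computations described above.
Fix a prime $p$, and let $\bT$ be the circle group.
By a cyclotomic spectrum we mean a bounded below $p$-complete spectrum $X$ with a $\bT$-action and an equivariant map $\varphi\colon X\to X^{tC_p}$.
Tensor products of cyclotomic spectra, $\THH$ and $\TC$ are all $p$-completed.
By \cite{NS},
\[ \TC(X)=\mathrm{fib}\bigl(\varphi^{h\bT}-\mathrm{can}\colon X^{h\bT}\to X^{t\bT}\bigr),\qquad X^{t\bT}\simeq(X^{tC_p})^{h\bT}. \]
We use two general facts from \cite[\S2]{CMM}.
If $X$ is connective, then $\TC(X)$ is $(-1)$-connective.
The functor $\TC(-)/p$ preserves colimits of connective cyclotomic spectra.

An \emph{order} will mean a commutative $\bZ_p$-algebra $R$, finitely generated and free as a module, such that $R\ip$ is a product of fields.

\subsection{$K(1)$-local K-theory of orders}

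We collect the known results that we need.

\begin{theorem}\label{inputs}
\begin{enumerate}[label=(\alph*)]
\item For every associative ring $A$, the map $K(A)\to K(A\ip)$ is a $K(1)$-equivalence.
\item For every order $R$, the cyclotomic trace $K(R)^\wedge_p\to\TC(R)$ is an isomorphism on $\pi_i$ for $i\ge0$.
\item Let $F$ be a finite extension of $\bQ_p$ with ring of integers $\calO$.
Then $\pi_3K(\calO)^\wedge_p\to\pi_3\LK K(F)$ is an isomorphism.
Every element of the ring $\pi_0\LK K(F)$ is the sum of an element of $\bZ_p$ and a nilpotent element.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem 1.1]{BCM}, and part (b) is \cite[Theorem C]{HM97}.
The first assertion of (c) combines the localization sequence with the Lichtenbaum-Quillen conjecture for local fields, proved in \cite{HM03} for odd $p$ and in \cite{RW} for $p=2$.
The second assertion comes from the multiplicative descent spectral sequence \cite{Thomason}.
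Since $F$ has cohomological dimension 2, the edge map $\pi_0\LK K(F)\to H^0(F;\bZ_p)=\bZ_p$ has nilpotent kernel.

\begin{corollary}\label{orders}
If $R\to R'$ is a map of orders that becomes an isomorphism after inverting $p$, then $\TC(R)\to\TC(R')$ is a $K(1)$-equivalence.
Moreover, $\LK\TC(\calO)\simeq\LK K(F)$ as ring spectra, and $\pi_3\TC(\calO)\to\pi_3\LK\TC(\calO)$ is an isomorphism.
\end{corollary}

\begin{proof}
Bounded above spectra are $K(1)$-acyclic.
So (a) and (b) give natural equivalences $\LK\TC(R)\simeq\LK K(R)\simeq\LK K(R\ip)$.
The last assertion then follows from (b) and (c).
\end{proof}

\subsection{Construction of the regulator}

The construction below is the one used in \cite[\S2]{AMMN} to produce the Beilinson fiber square.
We give the details because we need naturality for maps of cyclotomic spectra that do not come from maps of rings.

\begin{definition}
A cyclotomic spectrum $X$ is \emph{admissible} if it is connective, $\pi_0X$ is a finitely generated $\bZ_p$-module, and $\pi_iX$ is finite for $i>0$.
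\end{definition}

\begin{lemma}
If $R$ is an order, then $\THH(R)$ is admissible and $\pi_0\THH(R)=R$.
\end{lemma}

\begin{proof}
We have $\THH(R)\otimes_{\THH(\bZ)}\bZ_p\simeq\HH(R/\bZ_p)$.
The homotopy groups of this spectrum are finitely generated over $\bZ_p$.
They are finite in positive degrees, because $R\ip$ is \'etale over $\bQ_p$.
The Postnikov tower of $\THH(\bZ)$ gives a filtration of $\THH(R)$ with layers $\Sigma^i\HH(R/\bZ_p)\otimes_{\bZ_p}\pi_i\THH(\bZ)$.
Since $\pi_i\THH(\bZ)$ is finite for $i>0$, the lemma follows.
\end{proof}

Give $\bZ_p$ the trivial cyclotomic structure.
By \cite[Corollary IV.4.13]{NS}, there is a map of commutative cyclotomic ring spectra $\bZ_p\to\THH(\bF_p)$ that becomes an equivalence after applying $(-)^{tC_p}$.
Let $J$ be its fiber.
Then $J$ is a connective cyclotomic $\bZ_p$-module with $J^{tC_p}\simeq0$.

\begin{lemma}\label{tate}
For admissible $X$, there is a natural equivalence $\TC(X\otimes J)\simeq\Sigma(X\otimes J)_{h\bT}$.
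\end{lemma}

\begin{proof}
Write $X\otimes J=(X\otimes\bZ_p)\otimes_{\bZ_p}J$, and filter $X\otimes\bZ_p$ by its Postnikov tower as a $\bZ_p$-module with $\bT$-action.
Each layer is a shift of a finitely generated $\bZ_p$-module $M$, and the action on it is trivial because $\bT$ is connected.
The spectrum $M\otimes_{\bZ_p}J$ lies in the thick subcategory generated by $J$, so its $C_p$-Tate construction vanishes.
The Tate construction commutes with the limit of a tower whose fibers become highly connected \cite[Lemma I.2.6]{NS}.
Hence $(X\otimes J)^{tC_p}\simeq0$, and so $(X\otimes J)^{t\bT}\simeq0$.
It follows that $\TC(X\otimes J)=(X\otimes J)^{h\bT}$, and that the norm map from $\Sigma(X\otimes J)_{h\bT}$ to this spectrum is an equivalence.
\end{proof}

\begin{proposition}\label{regulator}
For admissible $X$, there is a $\bQ_p$-linear map
\[ \reg_X\colon\pi_0X\ip\longrightarrow\pi_3\TC(X)\ip, \]
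natural for all maps of admissible cyclotomic spectra.
It is an isomorphism when $X=\THH(R)$ for an order $R$.
\end{proposition}

\begin{proof}
By Lemma~\ref{tate}, we have natural maps
\[ \TC(X)\xrightarrow{\ a\ }\TC(X\otimes\bZ_p)\xleftarrow{\ b\ }\TC(X\otimes J)\simeq\Sigma(X\otimes J)_{h\bT}\xrightarrow{\ c\ }\Sigma(\pi_0X)_{h\bT}. \]
Here $c$ is induced by $X\otimes J\to X\otimes\bZ_p\to\pi_0X$.
The action on $\pi_0X$ is trivial, so $\pi_3$ of the last term is $H_2(B\bT;\pi_0X)=\pi_0X$.

Both $X\otimes J\to X\otimes\bZ_p$ and $X\otimes\bZ_p\to\pi_0X$ have bounded below fibers with finite homotopy groups.
Homotopy orbits preserve this property, so $c$ is an isomorphism on $\pi_*(-)\ip$.

The cofiber of $a$ is $\TC(X\otimes C)$, where $C$ is the cofiber of $\bS\to\bZ$ with the trivial cyclotomic structure.
The homology groups of $C$ are finite.
So for each $m$ there is an $m$-connected map $C_m\to C$ from a finite spectrum with finite homology.
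After $p$-completion, a power of $p$ annihilates the identity of $C_m$, and hence annihilates $\pi_*\TC(X\otimes C_m)$.
By the connectivity of $\TC$, these groups agree with $\pi_*\TC(X\otimes C)$ in degrees below $m-1$.
Therefore $a$ is also an isomorphism on $\pi_*(-)\ip$.
We define $\reg_X=a^{-1}bc^{-1}$ on $\pi_3(-)\ip$.

Now let $X=\THH(R)$.
The cofiber of $b$ is $\TC(B)$ for the connective ring spectrum $B=R\otimes_\bS\bF_p$, which has finite homotopy groups.
Let $\kappa$ be the quotient of $\pi_0B$ by its nilradical, a product of finite fields.
The map $B\to\kappa$ is surjective on $\pi_0$ with nilpotent kernel, and each homotopy group of its fiber has bounded exponent.
By \cite[\S3]{AMMN}, such a map induces an isomorphism on $\pi_*\TC(-)\ip$.
Since $\pi_i\TC(\kappa)=0$ for $i>0$ \cite{HM97}, the map $b$ is an isomorphism on $\pi_3(-)\ip$.
\end{proof}

\section{Cyclotomic traces on group rings}\label{s2}

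Here we show that summation over a $p$-stable set lifts to a map of cyclotomic spectra.
We then use the same decomposition of $\THH$ to split the assembly map.

\subsection{Cyclotomic traces}

Let $\calO$ be the ring of integers of a finite extension $F$ of $\bQ_p$.
If $A$ is an associative $\calO$-algebra, then $\THH(A)$ is a $\THH(\calO)$-module in cyclotomic spectra.

\begin{definition}
A \emph{cyclotomic trace functional} on $A$ is a map $\tau\colon\THH(A)\to\THH(\calO)$ of $\THH(\calO)$-modules in cyclotomic spectra.
Its \emph{underlying trace} is the $\calO$-linear map
\[ \tau_0\colon A\to\pi_0\THH(A)\to\pi_0\THH(\calO)=\calO. \]
We also write $\tau_0$ for the induced map $A\ip\to F$.
\end{definition}

Recall from \cite[\S IV.3]{NS} that $\THH(\bS[G])$ is the $p$-completion of $\Sigma^\infty_+\calL BG$, where $\calL BG$ is the free loop space.
Its Frobenius is induced by the equivariant map
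\[ \psi_p\colon\calL BG\to(\calL BG)^{hC_p} \]
that sends a loop to its $p$-fold iterate.
In general, a $\bT$-space $Y$ with an equivariant map $Y\to Y^{hC_p}$ determines a cyclotomic structure on $\Sigma^\infty_+Y$, functorially in $Y$.

The components of $\calL BG$ are the conjugacy classes of $G$, and $\psi_p$ carries the component of $g$ to a point lying over the component of $g^p$.
For a conjugation invariant set $\Sigma$, let $\calL_\Sigma$ be the union of the corresponding components.
If $\Sigma$ is $p$-stable, then $\psi_p$ preserves both $\calL_\Sigma$ and its complement.
So there is a splitting of cyclotomic spectra
\begin{equation}\label{split}
\THH(\bS[G])\simeq\Sigma^\infty_+\calL_\Sigma\oplus\Sigma^\infty_+\calL_{G\setminus\Sigma}.
\end{equation}

\begin{proposition}\label{grouptrace}
If $\Sigma\subset G$ is $p$-stable, then there is a cyclotomic trace functional on $\calO G$ whose underlying trace is
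\[ \sum_{g\in G}a_gg\longmapsto\sum_{g\in\Sigma}a_g. \]
\end{proposition}

\begin{proof}
Project to the first summand of (\ref{split}), and then apply the map $\calL_\Sigma\to\ast$.
This gives a map of cyclotomic spectra $\THH(\bS[G])\to\bS$.
On $\pi_0$ it sends the class of $g$ to $1$ if $g\in\Sigma$, and to $0$ otherwise.
Tensor this map with $\THH(\calO)$, and use $\THH(\calO G)\simeq\THH(\calO)\otimes\THH(\bS[G])$.
\end{proof}

\subsection{Splitting of the assembly map}

The material of this subsection is not used in Section~\ref{s3}.
Let $k$ be an algebraic extension of $\bQ_p$, and let $V$ be its valuation ring.

\begin{lemma}\label{finitegroups}
If $k$ is a splitting field for a finite group $H$, then the cyclotomic trace $K(VH)\to\TC(VH)$ is a $K(1)$-equivalence.
\end{lemma}

\begin{proof}
Write $K^{\mathrm{inv}}$ for the fiber of the $p$-completed trace.
The ring $V$ is a filtered union of orders, so $K^{\mathrm{inv}}(V)$ is $K(1)$-acyclic by Theorem~\ref{inputs}(b).
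Choose an $H$-stable lattice in each irreducible representation.
This embeds $VH$ in a product $\mathfrak M$ of matrix algebras over $V$, with $I=p^N\mathfrak M\subset VH$ for some $N$.
By Morita invariance, $K^{\mathrm{inv}}(\mathfrak M)$ is $K(1)$-acyclic.
The K-theory and $\TC$ of $VH/I$ and of $\mathfrak M/I$ are modules over $K(\bZ/p^N)$, which is $K(1)$-acyclic by Theorem~\ref{inputs}(a).
The lemma follows because $K^{\mathrm{inv}}$ satisfies excision \cite[\S3]{LT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{assembly}]
The fields $\bC$ and $\Qbar_p$ are isomorphic, so we may assume that $k$ is algebraic over $\bQ_p$.
By Theorem~\ref{inputs}(a), the map from $\alpha_V$ to $\alpha_k$ is a $K(1)$-equivalence on sources and on targets.
So it suffices to find a retraction of $\LK\alpha_V$.

Let $\Sigma$ be the set of elements of finite order, and put $Y=\THH(V)\otimes\Sigma^\infty_+\calL_\Sigma$.
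The splitting (\ref{split}) gives a map of cyclotomic spectra $\rho\colon\THH(VG)\to Y$.
On the level of spaces,
\[ \colim_{G/H}\calL BH\simeq\Bigl(\coprod_{g\in G}(\uE G)^g\Bigr)_{hG}\simeq\calL_\Sigma, \]
because $(\uE G)^g$ is contractible for $g\in\Sigma$ and empty otherwise.
Hence the composite of the assembly map for $\THH$ with $\rho$ is an equivalence $\colim_{G/H}\THH(VH)\simeq Y$.
By naturality of the trace, the composite
\[ \colim_{G/H}K(VH)\xrightarrow{\alpha_V}K(VG)\to\TC(VG)\xrightarrow{\rho}\TC(Y) \]
agrees with
\[ \colim_{G/H}K(VH)\to\colim_{G/H}\TC(VH)\to\TC\bigl(\colim_{G/H}\THH(VH)\bigr)\simeq\TC(Y). \]
In the second composite, the first map is a $K(1)$-equivalence by Lemma~\ref{finitegroups}, and the next is an equivalence mod $p$.
This gives the retraction.

For the last assertion we may take $m=p^s$.
By Suslin's theorem \cite{Suslin}, $K(\bC H)/m$ is a finite sum of copies of $ku/m$.
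So the cofiber of the map to its $K(1)$-localization has homotopy only in degrees at most $-2$.
Modulo $m$, $K(1)$-localization preserves colimits.
Thus the corresponding cofiber for the source of $\alpha_\bC$ has homotopy only in degrees at most $d-2$.
For $n\ge d$, the source of $\alpha_\bC$ therefore has the same $\pi_n(-;\bZ/m)$ as its $K(1)$-localization, and the retraction gives the splitting.
\end{proof}

\section{Integrality of cyclotomic traces}\label{s3}

We now compare the regulator with $K(1)$-localization.
The comparison applies to any algebra with a cyclotomic trace functional, and the main theorem is the case of a group ring.

\subsection{Values on idempotents}

\begin{theorem}\label{integrality}
Let $F$ be a finite extension of $\bQ_p$ with ring of integers $\calO$.
Let $A$ be a $p$-torsion-free associative $\calO$-algebra, and let $\tau$ be a cyclotomic trace functional on $A$.
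Then $\tau_0(\tr e)\in\bZ_p$ for every idempotent matrix $e$ over $A\ip$.
\end{theorem}

\begin{proof}
Morita invariance gives an equivalence $\THH(M_n(A))\simeq\THH(A)$ of cyclotomic $\THH(\calO)$-modules, which induces the matrix trace on $\pi_0$.
So we may replace $A$ by $M_n(A)$ and assume that $e\in A\ip$.
Put $t=\tau_0(e)\in F$.

Choose $N$ with $p^Ne\in A$, and consider the order
\[ R=\calO[x]/(x^2-p^Nx). \]
Let $\epsilon=x/p^N\in R\ip$.
Sending $x$ to $p^Ne$ defines a map of $\calO$-algebras $R\to A$, under which $\epsilon$ goes to $e$.
Composing with $\tau$ gives a map of cyclotomic $\THH(\calO)$-modules
\[ \Psi\colon\THH(R)\to\THH(A)\to\THH(\calO). \]
For $\lambda\in F$, define
\[ y_\lambda=\reg_{\THH(R)}(\lambda\epsilon)\in\pi_3\TC(R)\ip. \]
We compute $\Psi(y_\lambda)$ in two ways, writing $\reg$ for the regulator of $\THH(\calO)$.

First, on $\pi_0(-)\ip$ the map $\Psi$ sends $\lambda\epsilon$ to $\tau_0(\lambda e)=t\lambda$.
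The source and target of $\Psi$ are admissible, so Proposition~\ref{regulator} gives
\begin{equation}\label{first}
\Psi(y_\lambda)=\reg(t\lambda).
\end{equation}

Second, let $q_0,q_1\colon R\to\calO$ be the $\calO$-algebra maps with $q_0(x)=0$ and $q_1(x)=p^N$.
Then $q_0(\epsilon)=0$ and $q_1(\epsilon)=1$, so naturality of the regulator gives
\[ q_0(y_\lambda)=0,\qquad q_1(y_\lambda)=\reg(\lambda). \]
Let $E=\LK\TC(\calO)$.
The map $(q_0,q_1)\colon R\to\calO\times\calO$ is an isomorphism after inverting $p$.
By Corollary~\ref{orders}, it induces an equivalence of $E$-modules
\[ \LK\TC(R)\simeq E\times E. \]
Under this equivalence, $\Psi$ induces a map of $E$-modules $E\times E\to E$.
Such a map is given by a pair of elements $u_0,u_1\in\pi_0E$.
The image of $y_\lambda$ in $\pi_3(E\times E)\ip$ is $(0,\reg(\lambda))$.
Therefore, in $\pi_3E\ip$,
\begin{equation}\label{second}
\Psi(y_\lambda)=u_1\cdot\reg(\lambda).
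\end{equation}

By Proposition~\ref{regulator} and Corollary~\ref{orders}, the regulator is a $\bQ_p$-linear isomorphism from $F$ to $\pi_3E\ip$.
Equations (\ref{first}) and (\ref{second}) say that, under this isomorphism, $u_1$ acts on $F$ as multiplication by $t$.
By Theorem~\ref{inputs}(c), we can write $u_1=z+\nu$ with $z\in\bZ_p$ and $\nu$ nilpotent.
Then multiplication by $t-z$ is a nilpotent operator on the field $F$.
Hence $t=z\in\bZ_p$.
\end{proof}

\begin{note}
The $p$-completed $\THH$ of a $p$-torsion-free ring does not change when the ring is $p$-completed.
So Proposition~\ref{grouptrace} and Theorem~\ref{integrality} also apply to idempotent matrices over the $p$-adic Banach algebra of sums $\sum_ga_gg$ with $a_g\in F$ and $a_g\to0$.
\end{note}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Write $P\cong(kG)^ne$ and $t=r_P(\Sigma)$.
The coefficients of the entries of $e$ lie in a finitely generated subfield $k_0\subset k$, and $t\in k_0$.
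Let $\sigma\colon k_0\to\Qbar_p$ be any embedding.
Its image lies in a finite extension $F$ of $\bQ_p$, so $\sigma(e)$ is an idempotent matrix over $FG=(\calO G)\ip$.
Apply Theorem~\ref{integrality} to the functional of Proposition~\ref{grouptrace}.
We obtain
\[ \sigma(t)=\tau_0(\tr\sigma(e))\in\bZ_p. \]

The field $\Qbar_p$ is algebraically closed and has infinite transcendence degree over $\bQ$.
So every embedding of $\bQ(t)$ in $\Qbar_p$ extends to $k_0$, and hence sends $t$ into $\bZ_p$.
If $t$ were transcendental, there would be an embedding that sends $t$ to an element of absolute value greater than $1$.
Thus $t$ is algebraic, and all of its conjugates lie in $\bZ_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{farkas}]
Let $\Sigma$ be the set of elements of $p$-power order.
If $r_P$ vanishes on $\Sigma\setminus\{1\}$, then $r_P(1)=r_P(\Sigma)$.
This number is rational by Theorem~\ref{classical}, and it lies in $\bZ_p$ by Theorem~\ref{mainthm}.
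So $p$ does not divide its denominator.
This proves the first assertion, and it follows that $r_P(1)\in\Lambda^G$.
If $G$ is torsion-free, then $\Lambda^G=\bZ$, and Theorem~\ref{classical} excludes idempotents other than $0$ and $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{frobenius}]
We may enlarge $k$ so that it contains $\mu_m$.
Let $C=\langle c\rangle$ be cyclic of order $m$, and let $f$ be the order of $p$ in $(\bZ/m)^\times$.
In $G\times C$, consider the set
\[ \Sigma=\coprod_{i=0}^{f-1}S_p(g^{p^i})\times\{c^{p^i}\}. \]
The $p$th power map is a bijection on conjugacy classes of elements of finite order prime to $p$.
It permutes the classes of the elements $(g,c)^{p^i}$ cyclically, and it commutes with taking prime-to-$p$ parts.
Hence $\Sigma$ is $p$-stable.

For a character $\chi$ of $C$, let $e_\chi=\frac1m\sum_{a\in C}\chi(a)^{-1}a$.
Apply Theorem~\ref{mainthm} to the idempotent matrix $e\otimes e_\chi$ over $k[G\times C]$.
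It shows that the number
\[ t_\chi=\frac1m\sum_{i=0}^{f-1}r_P\bigl(S_p(g^{p^i})\bigr)\,\chi(c)^{-p^i} \]
is algebraic, with all conjugates in $\bZ_p$.
By orthogonality of characters,
\[ r_P(S_p(g))=\sum_\chi\chi(c)\,t_\chi, \]
which proves the first assertion.
If the centralizer of $g$ has no element of order $p$, then $S_p(g)$ is the conjugacy class of $g$, and the second assertion follows.
\end{proof}

\end{document}
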